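\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[a4paper, total={6in, 8in}]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\V}{\mathbb V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\p}{\mathfrak p}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\gr}{\operatorname{gr}}
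\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{The Grothendieck--Katz Conjecture and Hodge slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a reciprocity law for the direct summands of an arbitrary Gauss--Manin
connection. Along the orbits of the crystalline Frobenius, their average Hodge weights
depend on the prime only through its Frobenius element in a fixed number field. We
deduce the $p$-curvature conjecture for all subquotients of a Gauss--Manin connection
under conditions on Hodge numbers, with no hypothesis on algebraic cycles or on
monodromy at infinity. A second argument treats pencils with nodal fibres.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth connected quasi-projective complex variety and $f\colon Y\to X$ a
smooth projective morphism of relative dimension $d$. Put $\V=R^nf_*\Q$, and let $\cV$
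be its Gauss--Manin connection, with Hodge filtration $\Fil$. Katz \cite{Kat72} proved
that $\cV$ has finite monodromy if almost all of its $p$-curvatures vanish. Whether the
same holds for each subquotient of $\cV$ is an open question.

The difficulty is that the crystalline Frobenius permutes the summands of $\cV$. If one
summand has $p$-curvature zero, Katz's formula shows only that its \emph{predecessor}
under this permutation is unitary. One therefore needs to know how the permutation
varies with $p$. Andr\'e \cite[Section~16]{And04} controls it by assuming that a
motivic Galois group is connected, which is known for abelian varieties. Esnault and
Groechenig \cite[Theorems~4.4 and~8.2]{EG26} control it for privileged local systems,
and for summands singled out by their monodromy at infinity. Their trace fields are
cyclotomic.

In this note we use Hodge numbers. They can separate summands which are Galois conjugate
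and have the same monodromy at infinity.

\begin{defn}
The \emph{components} $\cV_i$, $i\in I$, of $\cV$ are its isotypic summands. The
\emph{slope} of $\cV_i$ is
\[
\mu_i=\frac1{r_i}\sum_a a\cdot\rk\gr^a_{\Fil}\cV_i,\qquad r_i=\rk\cV_i .
\]
The \emph{block} $\cV_{r,\mu}$ is the sum of the components of rank $r$ and slope $\mu$.
\end{defn}

Our key result, Theorem~\ref{thm:rec}, holds for every $f$ defined over a number field.
It provides a finite Galois extension $k/\Q$ and a finite collection of functions
$t\colon\Gal(k/\Q)\to\Q$, independent of the prime. At almost every prime $\p$ of $k$
these functions can be matched with the components so that
\[
\text{the $m$-th predecessor of $\cV_i$ has slope } t_i(\mathrm{Frob}_\p^m).
\]
This is an analogue of the Shimura--Taniyama formula. It requires no algebraic
correspondence acting on $Y$.

The main Theorem~\ref{thm:main} follows: \emph{the blocks satisfy the $p$-curvature
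conjecture, provided no block contains both a unitary and a non-unitary component.} We
obtain the conjecture for \emph{all} subquotients of $\cV$ in three cases.
\begin{itemize}
\item[1)] Components of equal rank and slope are conjugate over a field of definition
of $f$ (Corollary~\ref{cor:conj}).
\item[2)] The $\Q$-local system $\V$ is isotypic, and fewer than $\sqrt{|I|}$ components
have the slope of a unitary one (Theorem~\ref{thm:few}).
\item[3)] The map $f$ is the smooth part of a morphism from a smooth projective variety
to $\mathbb P^1$ with non-degenerate critical points (Corollary~\ref{cor:morse}).
\end{itemize}

These results fall short of the full question. Slopes cannot separate the components
within a block. In particular they give no information on self-dual components, whose
slope is always $n/2$. Case 3) concerns such components, and rests on a different and
simpler argument in the spirit of \cite{And04}.

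Several ingredients are borrowed. Controlling the Hodge--Tate weights of a determinant
by a Hecke character goes back to Serre and Tate \cite{Ser68}, and is a standard device
in the study of compatible systems. Deducing finiteness from the unit-root property of
all companions is due to Koshikawa \cite{Kos17}, and is used for the $p$-curvature
conjecture in \cite[Section~6]{EG26}. The contribution here is to use Hecke characters
to compare the Frobenius permutations at different primes.

\section{Components of a Gauss--Manin connection}

\subsection{Hodge theory}
The local system $\V$ is semi-simple \cite[Section~4.2]{Del71}. Let $Z$ be the centre of
$\End(\V)$. It is a product of number fields, and $\cV_i=e_i\cV$ for the primitive
idempotents $e_i$ of $Z\otimes\C$.

By \cite[Proposition~1.13]{Del87}, the $e_i$ respect $\Fil$, and $\cV_i$ is the tensor
product of a constant Hodge structure with a complex variation on an irreducible local
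system. The latter variation is unique up to shift. Hence $\cV_i$ is unitary if and only
if its Kodaira--Spencer map $\theta_i=\gr\nabla|_{\cV_i}$ is zero.

\subsection{Good models}\label{ss:model}
We say that a connection has \emph{vanishing $p$-curvatures} if it has a model over a
finitely generated ring $R\subset\C$ whose $p$-curvature is zero at all closed points of
$\operatorname{Spec}R$. This property passes to subquotients, to direct sums and to
conjugates under $\operatorname{Aut}(\C)$.

In proving the conjecture we may assume that $X$ is a curve and that $f$ is defined over
a number field. Indeed, spread out $f$, the $e_i$, a point $x\in X$ and a normal crossings
compactification of $X$ over a ring $R$ smooth over $\Z$. The resulting family is
topologically locally trivial. The $e_i$ are continuous idempotent sections of a local
system of \'etale algebras, so they are locally constant. Specializing to a nearby
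$\Qb$-point thus preserves the monodromy and Hodge numbers of each component. It also
preserves the vanishing of $p$-curvatures. We then restrict to a curve through $x$ whose
fundamental group surjects onto $\pi_1(X,x)$.

From now on $X$ is a curve, and $f$, $x$ and the $e_i$ are defined over a number field
$k\subset\Qb\subset\C$. We take $k$ Galois over $\Q$ and put $G=\Gal(k/\Q)$. We shall
enlarge $k$ finitely many times.

Let $W$ be a smooth projective compactification of $Y\times_XY$ over $k$. Restriction to
$Y_x\times Y_x$, the K\"unneth formula and Poincar\'e duality define a map
\begin{equation}\label{eq:rho}
\rho\colon H^{2d}(W)(d)\longrightarrow \End H^n(Y_x)
\end{equation}
in each cohomology theory. By the fixed part theorem \cite[Th\'eor\`eme~4.1.1]{Del71},
its image in Betti cohomology is $\End(\V)$. Its image in de Rham cohomology is therefore
the algebra $\End_\nabla(\cV)$ of horizontal endomorphisms.

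A prime $\p$ of $k$, above $p$, is \emph{good} if the following conditions hold. They
exclude finitely many primes.
\begin{itemize}
\item[a)] The prime $p$ is unramified in $k$, and $p>n+2$.
\item[b)] The curve $X$ with its compactification, $x$, $f$ and $W$ have good reduction.
\item[c)] On the model the Hodge sheaves are locally free, and the Hodge--de Rham
spectral sequence degenerates.
\item[d)] The $e_i$ are integral, and each non-zero $\theta_i$ is non-zero modulo $\p$.
\end{itemize}
We write $\sigma$ for the arithmetic Frobenius of $k_\p/\Q_p$, and $g_\p\in G$ for its
restriction to $k$. By Chebotarev's theorem, each $g\in G$ equals $g_\p$ for infinitely
many $\p$.

\subsection{The Frobenius permutation}\label{ss:perm}
Let $\p$ be good. Then $\cV$ defines an $F$-crystal on $X_\p$, with Frobenius $\Phi$.
Since \eqref{eq:rho} commutes with Frobenius, conjugation by $\Phi_x$ is a
$\sigma$-linear ring automorphism $\varphi$ of $\End_\nabla(\cV)\otimes_kk_\p$. It
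permutes the primitive central idempotents, and we write
\[
\varphi(e_i)=e_{\varphi_\p(i)} .
\]
Morphisms of isocrystals which agree at $x$ are equal. So on all of $X_\p$ we have
\begin{equation}\label{eq:phi}
\Phi\circ F^*e_i=e_{\varphi_\p(i)}\circ\Phi .
\end{equation}
In particular $\varphi_\p$ preserves ranks.

\begin{lem}[Katz]\label{lem:katz}
If $\cV_{\varphi_\p(i)}$ has $p$-curvature zero modulo $\p$, then $\cV_i$ is unitary.
\end{lem}

\begin{proof}
Take a $W(\bar\F_p)$-point of the model of $X$. By Mazur's theorem
\cite[Theorem~8.26]{BO78}, on the fibre at this point $\Phi$ is divisible by $p^a$ on
$\Fil^a$. Modulo $p$, the map $p^{-a}\Phi$ induces the inverse Cartier isomorphism from
$\gr^a_{\Fil}$ to the corresponding graded piece of the conjugate filtration. By
\eqref{eq:phi}, the idempotents therefore respect the conjugate filtration, and the
inverse Cartier isomorphism restricts to
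\[
F^*\gr_{\Fil}\cV_i\xrightarrow{\ \sim\ }\gr^{\rm conj}\cV_{\varphi_\p(i)}
\quad\text{on }X_\p .
\]
By \cite[Theorem~3.2]{Kat72}, it identifies $F^*\theta_i$ up to sign with the graded map
induced by the $p$-curvature. So $\theta_i$ vanishes modulo $\p$, and $\theta_i=0$ by d).
\end{proof}

\section{$p$-curvature conjecture}

A connection \emph{satisfies the $p$-curvature conjecture} if the vanishing of its
$p$-curvatures implies that its monodromy is finite.

\begin{thm}[Main Theorem]\label{thm:main}
Let $f\colon Y\to X$ be a smooth projective morphism to a smooth connected
quasi-projective complex variety, and let $r\ge1$. Assume that no unitary component of
$\cV$ of rank $r$ has the same slope as a non-unitary component of rank $r$. Then every
block $\cV_{r,\mu}$ satisfies the $p$-curvature conjecture.
\end{thm}

The variety $X$ may be projective. A block is in general neither defined over $\Q$ as a
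local system nor stable under Frobenius, so Katz's argument does not apply to it. The
proof is given in Section~\ref{sec:proof}.

\section{Hecke characters and crystalline Frobenius}

\subsection{Companions}
Let $C$ be a smooth geometrically connected curve over $\F_q$. A \emph{coefficient
object} on $C$ is a lisse Weil $\Qb_\ell$-sheaf if $\ell\nmid q$, and an overconvergent
$F$-isocrystal with coefficients in $\Qb_\ell$ if $\ell\mid q$. The word
\emph{geometric} refers to the object without its Frobenius structure.

We equip each object with an embedding $\iota\colon\Qb\to\Qb_\ell$. Two objects are
\emph{compatible} if at each closed point their characteristic polynomials of Frobenius
come from one and the same polynomial over $\Qb$.

\begin{fact}\label{fact:comp}
\begin{itemize}
\item[1)] An irreducible object whose determinant has finite order admits, for each
$\ell'$ and $\iota'$, a compatible irreducible object, called its \emph{companion}
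(\cite[Th\'eor\`eme~VII.6]{Laf02}, \cite[Theorem~4.4.1]{Abe18}).
\item[2)] A semi-simple object is determined by its characteristic polynomials
(Chebotarev's theorem, and \cite[Appendix~A.4]{Abe18}).
\item[3)] A pure object is geometrically semi-simple (\cite[Th\'eor\`eme~3.4.1]{Del80},
\cite[Section~3.5]{DAd20}).
\end{itemize}
\end{fact}

\begin{lem}\label{lem:comp}
Let $\cF$ and $\cF'$ be compatible pure objects. There is a bijection between their
geometric isotypic summands which commutes with Frobenius and preserves rank,
multiplicity and geometric triviality. A summand stable under Frobenius is compatible
with its partner, and their irreducible constituents are companions of one another.
\end{lem}

\begin{proof}
By 3), passing to semi-simplifications does not change the geometric objects. An
irreducible constituent of $\cF$ has algebraic Frobenius eigenvalues. So it is the twist,
by an algebraic constant, of an object whose determinant has finite order. By 1) it has a
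companion, and by 2) the sum of these companions is $\cF'$.

Apply this over a finite extension of $\F_q$ over which all constituents of $\cF$ and
$\cF'$ are geometrically irreducible. Two constituents are then geometrically isomorphic
if and only if they differ by a constant twist. By 2) this can be read off from
characteristic polynomials, and so can geometric triviality. This gives the bijection.
It is characterized by characteristic polynomials, so it commutes with Frobenius. The
last assertion holds because companions commute with extension of $\F_q$.
\end{proof}

Let $v$ be a good prime of $k$. On $X_v$ we have the sheaves $\V\otimes\Qb_\ell$ for
$v\nmid\ell$. We also have the $F$-isocrystal $\cV$, which is overconvergent by
\cite[Th\'eor\`eme~5]{Ber86}. These objects are pure and have the same characteristic
polynomials, with coefficients in $\Q$ (\cite{Del80}, \cite{KM74}). So they are
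compatible for all choices of embeddings. By tame specialization
\cite[Expos\'e~XIII]{SGA1}, the geometric monodromy group of $\V\otimes\Qb_\ell$ on
$X_v$ is the same as on $X$.

\subsection{Types}\label{ss:types}
The group $\Gal(\Qb/k)$ acts on the \'etale algebra $Z\otimes\Q_\ell$ through a finite
quotient. We enlarge $k$ so that this action is trivial for $\ell=2$. By
Lemma~\ref{lem:comp}, almost all Frobenius elements then act trivially for any given
$\ell$. So \emph{the action is trivial for every $\ell$}.

Fix $\iota\colon\Qb\to\Qb_\ell$. Let $I_\ell$ be the set of primitive idempotents of
$Z\otimes\Qb_\ell$. Each $j\in I_\ell$ cuts out a lisse sheaf
$\V_j\subset\V\otimes\Qb_\ell$ on the $k$-curve $X$. Consider the character
\[
\chi_j=\det\V_{j,x}\colon\Gal(\Qb/k)\to\Qb_\ell^\times .
\]
It is de Rham at the primes above $\ell$. At each good prime it is unramified or
crystalline, according as the prime is prime to $\ell$ or divides $\ell$.

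For $\tau\in G$, let $n_j(\tau)$ be the jump of the filtration on the line
$D_{dR}(\chi_j)$ attached to the embedding $\iota\tau\colon k\to\Qb_\ell$. Thus
$\Q_\ell(-1)$ has jump $1$. We use the following classical statement; see
\cite[Chapters~II and~III]{Ser68}, and \cite[Appendix~B]{Con11} for the crystalline
Frobenius.

\begin{fact}\label{fact:hecke}
There is an algebraic Hecke character $\psi_j$ of $k$, with values in $\Qb$, with the
following properties at every good prime $v$. The number $\iota\psi_j(v)$ is the value
of $\chi_j$ on the geometric Frobenius if $v\nmid\ell$. It is the eigenvalue of the
linearized crystalline Frobenius if $v\mid\ell$. Its ideal is
\begin{equation}\label{eq:ideal}
(\psi_j(v))=\prod_{\tau\in G}\tau(v)^{n_j(\tau)} .
\end{equation}
\end{fact}

The \emph{type} of $j$ is the function $t_j=n_j/\rk\V_j\colon G\to\Q$. We let $G$, and
hence $\Gal(\Qb/\Q)$, act on such functions by $(g\cdot t)(\tau)=t(g^{-1}\tau)$.

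Call $v$ \emph{split} if its residue characteristic splits completely in $k$. The primes
$\tau(v)$ are then distinct. So by \eqref{eq:ideal}, the rank and the single number
$\psi_j(v)$ determine $t_j$. Replacing this number by its conjugate under
$\gamma\in\Gal(\Qb/\Q)$ replaces $t_j$ by $\gamma\cdot t_j$.

\begin{prop}\label{prop:T}
The multiset $T=\{(\rk\V_j,t_j)\}_{j\in I_\ell}$ is independent of $\ell$ and $\iota$,
and is stable under $G$. If $Z$ is a field, its elements form a single $G$-orbit.
\end{prop}

\begin{proof}
Given $(\ell,\iota)$ and $(\ell',\iota')$, choose a good split prime $v\nmid\ell\ell'$.
Lemma~\ref{lem:comp} on $X_v$ gives a bijection $j\mapsto j'$ which preserves ranks and
satisfies $\psi_j(v)=\psi_{j'}(v)$. Hence $t_j=t_{j'}$. Replacing $\iota$ by
$\iota\gamma^{-1}$ replaces $t_j$ by $\gamma\cdot t_j$. So $T$ is stable under $G$.

Now fix $v$. For $j\in I_\ell$, let $P_j$ be the family of characteristic polynomials of
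$\V_j$ at the closed points of $X_v$, viewed over $\Qb$ through $\iota$. The $P_j$ are
distinct by Fact~\ref{fact:comp}. By Lemma~\ref{lem:comp} they form a set $P$ which does
not depend on $(\ell,\iota)$, as long as $v\nmid\ell$. In particular $\Gal(\Qb/\Q)$ acts
on $P$.

The bijection $\Hom(Z,\Qb_\ell)=I_\ell\to P$ is equivariant for the decomposition group
at $\ell$. By Chebotarev's theorem, the Galois sets $P$ and $\Hom(Z,\Qb)$ have the same
permutation character. They therefore have the same number of orbits. If $Z$ is a field,
$P$ is a single orbit. The map $P_j\mapsto(\rk\V_j,t_j)$ is equivariant, which proves
the last claim.
\end{proof}

\subsection{The reciprocity law}

\begin{thm}\label{thm:rec}
For every good prime $\p$ there is an enumeration $T=\{(r_i,t_i)\}_{i\in I}$ such that
\[
t_i(1)=\mu_i\qquad\text{and}\qquad t_{\varphi_\p(i)}=g_\p\cdot t_i .
\]
In particular $\cV_{\varphi_\p^{-m}(i)}$ has slope $t_i(g_\p^m)$ for all $m\in\Z$.
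\end{thm}

The enumeration may depend on $\p$, while $T$ does not.

\begin{proof}
Choose $\iota\colon\Qb\to\Qb_p$ inducing $\p$, and use it to view $k_\p$ inside $\Qb_p$.
The crystalline comparison theorem \cite{Fal89} gives
\[
D_{cris}(\V_x\otimes\Q_p)=\cV_x\otimes_kk_\p .
\]
It is functorial, and compatible with products and Poincar\'e duality, hence with
\eqref{eq:rho}. So it identifies the algebras $D_{cris}(\End(\V)\otimes\Q_p)$ and
$\End_\nabla(\cV)\otimes_kk_\p$, and also their centres. Since the Galois action on
$Z\otimes\Q_p$ is trivial, we obtain
\[
\bigoplus_{i\in I}k_\p\,e_i\;\simeq\;Z\otimes_\Q k_\p,\qquad \varphi=1\otimes\sigma .
\]
Thus $e_i$ defines a primitive idempotent $b(i)$ of $Z\otimes\Qb_p$. The map
$b\colon I\to I_p$ is a bijection. Put $t_i=t_{b(i)}$.

The filtered space $D_{dR}(\V_{b(i),x})$ at the embedding $\iota$ is
$\cV_{i,x}\otimes_{k,\iota}\Qb_p$. So $\V_{b(i)}$ has rank $r_i$, and taking determinants
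gives $t_i(1)=\mu_i$.

Extend $\sigma$ to $\Qb_p$. The formula $\varphi=1\otimes\sigma$ says that
$\V_{b(\varphi_\p(i))}$ is obtained from $\V_{b(i)}$ by applying $\sigma$ to the
coefficients. Its Hecke character is therefore $\gamma\circ\psi_{b(i)}$, where
$\gamma=\iota^{-1}\sigma\iota$. As $\gamma|_k=g_\p$, its type is $g_\p\cdot t_i$. The
last assertion follows from $(g_\p^{-m}\cdot t_i)(1)=t_i(g_\p^m)$.
\end{proof}

\section{Proof of the main Theorem}\label{sec:proof}

We do not know that the action of $G$ on $T$ corresponds to Galois conjugation of the
complex local systems. So we cannot conclude from the integrality of $\V$, and we use
companions at one split prime instead.

Fix a connected finite \'etale cover $X'\to X$ which trivializes every summand of
$\V\otimes\C$ with finite monodromy. We may assume that $k$ was chosen so that $X'$ is
defined over it. We add to the conditions on a good prime that this cover has good
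reduction.

\begin{prop}\label{prop:finite}
Let $\p$ be good and split, and enumerate $T$ as in the proof of Theorem~\ref{thm:rec}.
Let $i\in I$. Assume that every component of rank $r_i$ with slope in $t_i(G)$ is
unitary. Then $\cV_i$ has finite monodromy.
\end{prop}

\begin{proof}
Here $k_\p=\Q_p$, so $\varphi_\p$ is the identity. Each $\cV_j$ is thus an overconvergent
$F$-isocrystal on $X_\p$. We extend coefficients to $\Qb_p$ and fix $\ell\ne p$.

\smallskip
\emph{Step 1. The $\cV_j$ are the geometric isotypic summands of the isocrystal $\cV$.}
The algebra $\End_\nabla(\cV)\otimes_k\Qb_p$ injects into the endomorphism algebra of the
isocrystal. By Lemma~\ref{lem:comp}, applied to $\cV$ and $\V\otimes\Qb_\ell$, the latter
has dimension $\dim_\Q\End(\V)$. So the two algebras are equal, which proves the claim.
The same count on $X'$ gives
\begin{equation}\label{eq:H0}
H^0_{dR}(X',\cV)\otimes_k\Qb_p=H^0_{rig}(X'_\p,\cV).
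\end{equation}

\smallskip
\emph{Step 2. If $\cV_j$ is unitary and $\cE$ is an irreducible constituent of the
$F$-isocrystal $\cV_j$, then $\cE nd(\cE)$ is unit-root.}
By Step 1, $\cV_j$ is geometrically a multiple of one irreducible isocrystal. This
isocrystal is isomorphic to its Frobenius pullback, so it carries a Frobenius structure.
It follows that $\cE$ is geometrically irreducible, and that $\cV_j=\cE\otimes M$ with
$M$ constant. Hence $\cE nd(\cE)$ is the commutant $\cA$ of $\End_\nabla(\cV_j)$ in
$\cE nd(\cV_j)$. This commutant is defined over $k$ and stable under Frobenius.

As $\theta_j=0$, each $\Fil^a\cV_j$ is horizontal. By semi-simplicity it is the image of
a horizontal endomorphism, so $\cA$ preserves it. In other words
$\cA\subset\Fil^0\cE nd(\cV)$.

Let $y$ be a lift of a closed point of $X_\p$ to the Witt vectors of its residue field.
The filtered $\varphi$-module $\End H^n_{dR}(Y_y)$ is weakly admissible, and $\cA_y$ is a
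$\varphi$-stable subspace of its $\Fil^0$. So the Newton slopes of $\cA_y$ are
non-negative. The trace form on $\cA_y$ is non-degenerate and compatible with Frobenius,
so these slopes are symmetric about zero. They are therefore all zero.

\smallskip
\emph{Step 3. Let $\cE$ be an irreducible constituent of $\cV_i$. Then the Frobenius
eigenvalues of $\cE nd(\cE)$ are roots of unity.}
Let $\gamma\in\Gal(\Qb/\Q)$. Apply Lemma~\ref{lem:comp} to two copies of $\cV$, with the
embeddings $\iota$ and $\iota\gamma^{-1}$. By Step 1 we obtain a component $\cV_j$ of
rank $r_i$ whose characteristic polynomials are the $\gamma$-conjugates of those of
$\cV_i$. Comparing determinants at $x$ and using Fact~\ref{fact:hecke}, we get
\[
\psi_{b(j)}(\p)=\gamma\bigl(\psi_{b(i)}(\p)\bigr).
\]
Since $\p$ is split, $t_j=\gamma\cdot t_i$. Hence $\mu_j=t_j(1)\in t_i(G)$, and $\cV_j$
is unitary by assumption. The companion of $\cE$ is a constituent of $\cV_j$, so Step 2
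applies to it.

Now let $\alpha,\beta\in\Qb$ be Frobenius eigenvalues of $\cE$ at the same closed point.
We have shown that $\iota\gamma(\alpha/\beta)$ is a $p$-adic unit for every $\gamma$.
Both numbers occur in $H^n$ of the same smooth projective variety over a finite field.
So $\alpha/\beta$ is a unit at all other finite places, and has absolute value one at
all infinite places. By Kronecker's theorem it is a root of unity.

\smallskip
\emph{Step 4. Conclusion.}
Let $\cE_\ell$ be the companion of $\cE$ among the constituents of $\V\otimes\Qb_\ell$ on
$X_\p$. The Frobenius eigenvalues of $\cE nd(\cE_\ell)$ are roots of unity of bounded
degree over $\Q_\ell$. So their orders divide some integer $m$. By Chebotarev's theorem,
the $m$-th power of every element of the monodromy group of $\cE nd(\cE_\ell)$ is
unipotent. The Zariski closure of its geometric monodromy group is reductive, hence
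finite. The determinant of $\cE_\ell$ has finite order geometrically
\cite[Proposition~1.3.4]{Del80}. So $\cE_\ell$ has finite geometric monodromy.

By the choice of $X'$ and tame specialization, $\cE_\ell$ is geometrically trivial on
$X'_\p$. By Lemma~\ref{lem:comp} the same holds for $\cE$, and thus for $\cV_i$.
Applying $e_i$ to \eqref{eq:H0} gives $\dim H^0_{dR}(X',\cV_i)=r_i$. So the connection
$\cV_i$ is trivial on $X'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We make the reductions of Section~\ref{ss:model}. Assume that $\cV_{r,\mu}$ has
$p$-curvature zero at almost all primes of $k$.

Let $(r,t)\in T$ with $t(1)=\mu$, and let $g\in G$. Choose a good prime $\p$ with
$g_\p=g$ at which the $p$-curvature of $\cV_{r,\mu}$ is zero. By Theorem~\ref{thm:rec} we
have $(r,t)=(r_i,t_i)$ for some $i$. Then $\mu_i=\mu$, so $\cV_i\subset\cV_{r,\mu}$. By
Lemma~\ref{lem:katz}, the component $\cV_{\varphi_\p^{-1}(i)}$ is unitary. It has rank
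$r$ and slope $t(g)$. By hypothesis, every component of rank $r$ and slope $t(g)$ is then
unitary.

This conclusion does not involve $\p$, and it holds for all such $t$ and all $g$. Now
take a good split prime and the corresponding enumeration of $T$. Every component $\cV_i$
of $\cV_{r,\mu}$ has $r_i=r$ and $t_i(1)=\mu$. So it satisfies the assumption of
Proposition~\ref{prop:finite}, and has finite monodromy.
\end{proof}

\section{Applications}

\begin{cor}\label{cor:conj}
Let $f$ be defined over a subfield $k_0\subset\C$. Assume that any two components of
$\cV$ of the same rank and slope are conjugate under $\operatorname{Aut}(\C/k_0)$. Then
every subquotient of $\cV$ satisfies the $p$-curvature conjecture. This holds in
particular if the pairs $(r_i,\mu_i)$ are distinct.
\end{cor}

\begin{proof}
Conjugation preserves the vanishing of $\theta_i$. So the hypothesis of
Theorem~\ref{thm:main} holds for all $r$. By semi-simplicity it suffices to treat an
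irreducible summand. If it has vanishing $p$-curvatures, then so do the component
containing it and all conjugates of this component. Their sum is a block.
\end{proof}

\begin{cor}
Assume that $\cV$ is multiplicity free, and that no non-unitary component has integral
slope. Then the maximal unitary subconnection of $\cV$ satisfies the $p$-curvature
conjecture. So does its part of any given Hodge type, for instance the largest
subconnection contained in $\Fil^n$.
\end{cor}

\begin{proof}
An irreducible unitary component has a single Hodge type $(a,n-a)$, so its slope is the
integer $a$. The hypothesis of Theorem~\ref{thm:main} therefore holds, and the
subconnections in question are sums of blocks.
\end{proof}

For $n=2$, the condition on slopes says that $h^{2,0}\ne h^{0,2}$ on each non-unitary
component.

The next statement needs neither conjugacy nor the hypothesis of Theorem~\ref{thm:main}.

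\begin{thm}\label{thm:few}
Assume that $\V$ is isotypic over $\Q$, so that $Z$ is a field of degree $N=|I|$. Let
$\Sigma$ be the set of slopes of unitary components, and let $u$ be the number of
components with slope in $\Sigma$. If $u^2<N$, then no non-zero subquotient of $\cV$ has
vanishing $p$-curvatures. In particular all subquotients satisfy the $p$-curvature
conjecture.
\end{thm}

\begin{proof}
It suffices to treat a component $\cV_i$ in the setting of Section~\ref{ss:model}. At a
good split prime $\varphi_\p$ is the identity. So if $\cV_i$ is not unitary, its
$p$-curvature is non-zero there by Lemma~\ref{lem:katz}. We may thus assume
$\mu_i\in\Sigma$.

All components have the same rank, so we omit it from $T$. By Theorem~\ref{thm:rec},
exactly $u$ of the $N$ members $t$ of $T$ satisfy $t(1)\in\Sigma$. By
Proposition~\ref{prop:T}, $T$ is one $G$-orbit with constant multiplicity. Since
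$t(g)=(g^{-1}\cdot t)(1)$, each $t\in T$ satisfies $t(g)\in\Sigma$ for a proportion $u/N$
of the elements $g\in G$. Hence
\[
\frac1{|G|}\sum_{g\in G}\#\{t\in T:\ t(1)\in\Sigma,\ t(g)\in\Sigma\}=\frac{u^2}N<1 .
\]
Choose $g$ whose term is zero. For each good $\p$ with $g_\p=g$, the component
$\cV_{\varphi_\p^{-1}(i)}$ has slope $t_i(g)\notin\Sigma$, so it is not unitary. By
Lemma~\ref{lem:katz}, the $p$-curvature of $\cV_i$ is non-zero at these infinitely many
primes.
\end{proof}

\section{Variant}

Self-dual components all have slope $n/2$, but they can sometimes be separated by one
algebraic cycle on $W$. Call a linear form $\lambda\colon Z\to\Q$ \emph{algebraic} if it
extends to $\End(\V)$ in such a way that $\lambda\circ\rho$ is integration over an
algebraic cycle with rational coefficients. These forms constitute a $\Q$-vector space.
The following is a version of the argument of \cite[Section~16]{And04}.

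\begin{prop}\label{prop:cycle}
In the setting of Section~\ref{ss:model}, let $K$ be a simple factor of $Z$. Assume that
every linear form on $Z$ which factors through $K$ is algebraic. Then each component
belonging to $K$ satisfies the $p$-curvature conjecture.
\end{prop}

\begin{proof}
The components $\cV_i$ belonging to $K$ correspond to the embeddings $s_i\colon K\to\C$.
Write $K=\Q(\alpha)$ with $\alpha\ne0$. Put
$\lambda(z)=\operatorname{Tr}_{K/\Q}(\alpha z_K)$, where $z_K$ is the image of $z$ in
$K$. Then $\lambda(e_i)=s_i(\alpha)$ if $i$ belongs to $K$, and $\lambda(e_i)=0$
otherwise.

Every cycle on $W_\C$ is homologous to one defined over $\Qb$. So we may assume that the
cycle giving $\lambda$ is defined over $k$. Then $\lambda(e_i)\in k$. For almost all
$\p$, integration over the cycle commutes with the crystalline Frobenius. This gives
$\lambda(e_{\varphi_\p(i)})=g_\p(\lambda(e_i))$. Hence $\varphi_\p$ preserves the set of
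components belonging to $K$, and
\[
s_{\varphi_\p(i)}=g_\p\circ s_i .
\]

Suppose that one of these components has vanishing $p$-curvatures. The group $G$ is
transitive on the $s_i$. By Chebotarev's theorem and Lemma~\ref{lem:katz}, all of these
components are unitary. Their sum is the complexification of a summand of $\V$, whose
monodromy preserves a lattice. This monodromy is discrete and bounded, hence finite.
\end{proof}

Nodes of fibre products are a familiar source of cycles, see \cite{Sch88}. They provide
the linear forms that we need.

\begin{thm}\label{thm:node}
Let $X$ be a curve. Assume that $f$ extends to a morphism $\bar f\colon\bar Y\to\bar X$
of smooth projective varieties. Let $s\in\bar X$ be a point above which all critical
points of $\bar f$ are non-degenerate. Then every irreducible summand $\cE$ of $\cV$ with
non-trivial monodromy around $s$ satisfies the $p$-curvature conjecture.
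\end{thm}

\begin{proof}
The hypotheses survive the specialization of Section~\ref{ss:model}. By the
Picard--Lefschetz formula we have $n=d$, and we may assume $n>0$. If $n$ is odd, the
monodromy $h$ around $s$ is unipotent, so it has infinite order on $\cE$. Then $\cE$ does
not have vanishing $p$-curvatures \cite[Theorem~8.1]{Kat82}.

Let $n$ be even. Let $P_a$ be the critical points above $s$, and let $\delta_a$ be their
vanishing cycles in a nearby fibre. The $\delta_a$ are pairwise orthogonal, of square
$\pm2$, and their span $\Delta$ is the image of $h-1$. So $\Delta$ is non-degenerate and
stable under $Z$. The factor $K$ of $Z$ to which $\cE$ belongs acts non-trivially on
$\Delta$. Hence the span of the forms
\[
\lambda_{ab}(z)=\langle z\delta_a,\delta_b\rangle
\]
contains all forms which factor through $K$. By Proposition~\ref{prop:cycle}, it suffices
to show that each $\lambda_{ab}$ is algebraic.

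Up to sign, $\lambda_{ab}\circ\rho$ is integration over $\delta_a\times\delta_b\subset W$.
Near $(P_a,P_b)$, the variety $\bar Y\times_{\bar X}\bar Y$ has the analytic equation
\[
u_0^2+\dots+u_n^2=w_0^2+\dots+w_n^2 .
\]
Take for $W$ a resolution which is the blow-up of the origin near each such point. The
exceptional divisor above $(P_a,P_b)$ is a smooth quadric $Q$. For a fibre close to $s$,
the cycle $\delta_a\times\delta_b$ lies in a neighbourhood of $Q$ which deformation
retracts onto $Q$. Its class thus comes from $H_{2n}(Q,\Q)$, which is spanned by linear
subspaces. So it is algebraic.
\end{proof}

\begin{cor}\label{cor:morse}
Let $\bar f\colon\bar Y\to\mathbb P^1$ be a morphism from a smooth projective complex
variety, all of whose critical points are non-degenerate. Several critical points may lie
in one fibre. Then every subquotient of the Gauss--Manin connections of $\bar f$
satisfies the $p$-curvature conjecture.
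\end{cor}

\begin{proof}
A non-trivial irreducible summand has non-trivial monodromy around some critical value,
since $\mathbb P^1$ is simply connected. Theorem~\ref{thm:node} applies to it.
\end{proof}

\end{document}
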